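\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lef}{\operatorname{Lef}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\lsw}{\lambda_{SW}}
\newcommand{\lfo}{\lambda_{FO}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}
\title[Casson-type invariants of homology cobordisms]{The Furuta--Ohta and Seiberg--Witten invariants of a homology cobordism agree}
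\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth homology $S^1\times S^3$ in which an embedded integral homology sphere generates the third homology. We prove that $\lsw(X)=-\lfo(X)$, as conjectured by Mrowka, Ruberman and Saveliev. It follows that the Furuta--Ohta invariant of $X$ reduces modulo two to the Rohlin invariant, and that every homology cobordism between homology spheres of Rohlin invariant one carries an irreducible $SU(2)$ representation. The proof uses a one-dimensional cobordism of $PU(2)$ monopoles with instanton number one.
\end{abstract}
\maketitle
\subsection*{MSC 2020:} 57K41, 57R58, (57K31, 58D27)

\section*{Introduction}
Zentner \cite{Z} used a one-dimensional cobordism of $PU(2)$ monopoles to show that Teleman's Casson-type invariant of negative definite four-manifolds is zero. He pointed out that the older invariant of Furuta and Ohta \cite{FO} is in general non-zero and is related to Seiberg--Witten theory. That invariant, $\lfo(X)$, is a quarter of the signed number of irreducible flat $SU(2)$ connections on a $\Z[\Z]$-homology $S^1\times S^3$. Furuta and Ohta conjectured that its parity is the Rohlin invariant. Mrowka, Ruberman and Saveliev constructed an integer lift $\lsw(X)$ of the Rohlin invariant from the Seiberg--Witten equations, and made the stronger conjecture \cite[Conjecture B]{MRS} that
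\begin{equation}\label{conj}
\lsw(X)=-\lfo(X).
\end{equation}

This identity is known for products $S^1\times Y$ by Lim's theorem \cite{Lim,MRS}, and for large classes of mapping tori of finite order by work of Lin, Ruberman and Saveliev \cite{RS,LRS2,LRS3}. In these cases the two sides are computed separately. The two invariants are also known to satisfy parallel splitting formulae \cite{LRS1,An} and parallel torus surgery formulae \cite{Ma1,Ma2}.

In this article we prove (\ref{conj}) for every $X$ in which $H_3(X;\Z)$ is generated by an embedded integral homology sphere $Y$ (Theorem \ref{main}). These are the manifolds obtained by closing up an arbitrary homology cobordism from $Y$ to itself. The conjecture of Furuta and Ohta follows for the same manifolds. We also deduce that a homology cobordism from a homology sphere of Rohlin invariant one always carries an irreducible $SU(2)$ representation. For the product cobordism this is Casson's theorem. In general it is a strong form of the statement in Akbulut's problem \cite[Problem 4.95]{Kirby}, for which see also Taubes \cite{Taubes} and Daemi \cite{Daemi}. We do not treat manifolds $X$ without a homology sphere cross-section.

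Zentner's argument needs a twisted Dirac operator of positive index. On the trivial bundle over $X$ the index is zero. The flat connections and the Seiberg--Witten monopoles are then isolated $PU(2)$ monopoles, and nothing connects them. We therefore pass to instanton number one, where the index is $-1$. We cut the moduli space down by fixing the holonomy around a loop and the Chern--Simons invariant on $Y$. The quotient by the circle action is a one-manifold with, algebraically, one end for each Seiberg--Witten monopole. Its boundary consists of instantons whose Dirac operator has a kernel. The index theorem converts the number of these instantons into a Pontryagin number. Stretching the neck along $Y$ converts that number into a trace involving the square of the $u$-map in instanton Floer homology. By Fr\o yshov's theorem that $u^2-64$ is nilpotent \cite{Fr}, this trace is essentially a multiple of $\lfo(X)$. The contributions of the trivial connection are never computed, since they cancel when $X$ is compared with $S^1\times Y$.

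The cobordism method and the use of instantons with harmonic spinors are due to Pidstrigach and Tyurin \cite{PT} and Okonek and Teleman \cite{OT}. Feehan and Leness \cite{FL} studied Seiberg--Witten moduli spaces in the first lower Uhlenbeck stratum when $b_2^+>0$. The choice of instanton number one was suggested by the description of the theory with one fundamental matter field in \cite{GNY}. We do not need a general gluing theorem for $PU(2)$ monopoles. Our two constraints confine the relevant bubbles to an arc, and near this arc we decouple the equations. The analysis we quote is the usual compactness and gluing theory for instantons and linear Dirac operators \cite{D86,DK,DF}.

\section{Instantons on a homology $S^1\times S^3$ with a long neck}
In this section we fix the geometric data and state what we need from Floer theory.

\subsection{The two invariants}
Let $Y$ be an oriented integral homology sphere and $W$ a smooth integral homology cobordism from $Y$ to itself. Identifying the two ends gives a closed manifold $X_W$. We fix a spin structure on it and the homology orientation dual to $Y$. Given a metric on $W$ which is a product near the boundary, let $W^+$ be $W$ with cylindrical ends attached, and let
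\[
X_T=W\cup\,[-T,T]\times Y
\]
be $X_W$ with a neck inserted. The neck coordinate is $s$. A \emph{band} is a piece $(s-1,s+1)\times Y$, and the \emph{central band} is the one with $s=0$.

Let $E_\kappa\to X_T$ be the $SU(2)$ bundle with $c_2=\kappa$, and $M_\kappa$ its perturbed instanton moduli space, of expected dimension $8\kappa$. Since $H^2(X_T;\Z)=0$, reducible connections occur only for $\kappa=0$. By definition
\[
\lfo(X_W)=\tfrac14\,\#M_0^*,\qquad \lsw(X_W)=\#M_{SW}(X_T)-w(X_T).
\]
Here $M_0^*$ is the irreducible part of $M_0$, the space $M_{SW}$ consists of the irreducible Seiberg--Witten monopoles for a small generic perturbation, and $w$ is the index correction of \cite{MRS}. The signs are such that, with $\lambda$ the Casson invariant,
\begin{equation}\label{product}
\lfo(S^1\times Y)=\lambda(Y)=-\lsw(S^1\times Y).
\end{equation}

\begin{proposition}[\cite{LRS1}]\label{metric}
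There are metrics on $Y$ and $W$ for which the spin Dirac operators on $Y$ and $W^+$ are invertible. For such metrics and large $T$, the Dirac operator on $X_T$ coupled to any flat unitary line bundle is invertible, and $w(X_T)$ depends only on the Riemannian manifold $Y$.
\end{proposition}

We fix such metrics. A number or sign is called \emph{universal} if it does not depend on $Y$, on $W$ or on any choices. Whenever we count a compact zero set of an oriented Fredholm section, or treat it as a manifold, a small generic finite-dimensional perturbation near this compact set is understood.

\subsection{Holonomy perturbations and broken loops}\label{loops}
We perturb the Chern--Simons function of $Y$ and the anti-self-duality equation on $W^+$ by small holonomy perturbations, as in \cite{DF}. We arrange that the critical points are non-degenerate and that the moduli spaces of index at most seven over $\R\times Y$ and $W^+$ are regular. The trivial connection $\theta$ needs no perturbation. We may therefore use functions of holonomies which vanish near commuting tuples, so that the perturbation vanishes near all reducible connections.

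Finitely many thin loops in $Y$ suffice, and we choose a point $y_0\in Y$ outside them. Let $\gamma\subset X_T$ be an embedded loop which meets the neck in $[-T,T]\times\{y_0\}$. For a generic perturbation on $W$, no instanton of index zero on $W^+$ from a critical point to itself has holonomy $\pm1$ along $\gamma$. On $X_T$ we obtain an equation $F_A^++\pi(A)=0$, where $\pi(A)$ is bounded in $L^\infty$. The term $\pi(A)$ vanishes near the arc
\[
I=[-1,1]\times\{y_0\}\subset\gamma
\]
and does not depend on the values of $A$ near $I$. As the perturbations are small, $M_\kappa$ is empty for $\kappa<0$. With holonomy perturbations, convergence away from bubbles is in $L^p_1$ for all $p$; see \cite{K,Z}.

Lifts of critical points to the infinite cyclic cover of the configuration space $\B(Y)$ have integer degrees. The lifts of $\theta$ are $\theta_{8i}$, of degree $8i$. A trajectory, or an instanton on $W^+$, from $\alpha$ to $\beta$ has index $\deg\alpha-\deg\beta$, less three if $\alpha$ is a lift of $\theta$.

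As $T\to\infty$, a sequence in $M_\kappa$ has a subsequence converging to a \emph{broken loop}. This consists of an instanton on $W^+$, a chain of non-constant trajectories from its outgoing to its incoming limit, and possibly bubbles. The indices of the pieces, plus $3$ for each junction at $\theta$ and $8$ for each bubble, add up to $8\kappa$. The trivial connection on $W^+$ has index $-3$. Every other instanton on $W^+$ has non-negative index, and trajectories have positive index. This has the following consequences.

For $\kappa=0$ the loop is either trivial or an instanton of index zero from an irreducible critical point to itself. Solutions near the trivial loop are flat, and trivial on $W$ because $H^1(W;\R)=0$. They are the reducible flat connections. Each instanton of the second kind glues in two ways to a regular point of $M_0^*$, at which $\Hol_\gamma\neq1$.

For $\kappa=1$, if there is a bubble then what remains is a loop with $\kappa=0$. If there is no bubble and the loop meets $\theta$, then its non-trivial pieces form a single chain from $\theta_8$ to $\theta_0$, of total index $5$. The irreducible junctions of this chain have degrees between $0$ and $5$.

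\subsection{The Floer complex}\label{floer}
Choose disjoint connected open sets $Y_0\ni y_0$ and $Y_1\ni y_1$ in $Y$, on each of which every irreducible critical point remains irreducible. For $i=0,1$, take two generic sections of the complexified adjoint base point bundle at $(0,y_i)$, over the space of irreducible connections on a band. Let $V_i$ be the locus where they are linearly dependent. It has codimension four and represents $-p_1=4c_2$. The base point bundle is locally trivial, so we may require:
\begin{equation}\label{avoid}
\parbox{0.8\textwidth}{$V_i$ contains no connection whose restriction to $(-1,1)\times Y_i$ is close to that of an irreducible critical point.}
\end{equation}

Let $(C,d)$ be the $\Z/8$-graded rational Floer complex and $H$ its homology. Counting trajectories of index four whose central band lies in $V_i$ gives maps $v_i$ of degree $-4$. Trajectories of index one to and from $\theta$ give $\delta_1:C_1\to\Q$ and $\delta_2\in C_4$. Instantons of index zero on $W^+$ give a chain map $\ell$, a map $\Delta_1:C_0\to\Q$ and an element $\Delta_2\in C_5$. Finally, extend the sections defining $V_0$ to base points moving along $\gamma$ through $W^+$. Counting instantons of index three together with a point of $\gamma$ at which these sections are dependent gives a map $\eta$ of degree $-3$.

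The following is proved in \cite{Fr}, where (\ref{relv}) is attributed to Donaldson and Furuta. We use homological notation and absorb signs and a factor $2$ into the definitions.

\begin{proposition}[\cite{Fr}]\label{froyshov}
We have $\delta_1d=0$, $d\delta_2=0$ and
\begin{gather}
dv_i-v_id=\delta_2\delta_1,\label{relv}\\
\Delta_1d=\delta_1-\delta_1\ell,\qquad d\Delta_2=\delta_2-\ell\delta_2,\label{reld}\\
(\eta d+\ell v_0+\Delta_2\delta_1)+(d\eta-v_0\ell+\delta_2\Delta_1)=0.\label{relW}
\end{gather}
Let $\widehat H$ be the quotient of $\bigcap_n\ker(\delta_1v_0^n)\subset H$ by the span of the classes $v_0^n\delta_2$. Then $v_0$ and $\ell$ induce commuting endomorphisms $u$ and $\ell$ of $\widehat H$, and $u^2-64$ is nilpotent.
\end{proposition}

Equation (\ref{relW}) counts the ends of the one-manifold defined like $\eta$ but in index four. The first bracket counts the ends at which a trajectory escapes along the incoming cylinder. Its term $\Delta_2\delta_1$ is the evaluation of $-p_1$ on $SO(3)\times\gamma$, where $SO(3)$ is the space of gluing parameters at $\theta$. The maps $v_0$ and $v_1$ are chain homotopic, since a trajectory of index four between irreducibles cannot break at $\theta$.

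We orient moduli spaces compatibly with gluing and with the addition of instantons \cite{D87}. Closing up a chain at an irreducible junction $\alpha$ then multiplies its orientation by $(-1)^{\deg\alpha}$ and a universal sign. In particular
\begin{equation}\label{lef}
4\lfo(X_W)=\#M_0^*=\pm2\Lef(\ell\,|\,H)
\end{equation}
with a universal sign; compare \cite{An}.

\subsection{A circle-valued function}
We give each lift of a critical point a \emph{weight} $n$ by
\[
n(\alpha)=\left\lfloor\frac{\deg\alpha+1}{8}\right\rfloor\quad\text{for irreducible }\alpha,\qquad n(\theta_{8i})=i-1 .
\]
Thus the points of weight zero are $\theta_8$ and the irreducibles of degree $-1,\dots,6$. Normalise $cs:\B(Y)\to\R/\Z$ so that its lift increases by one when the degree increases by eight.

\begin{lemma}\label{weight}
There is a polynomial $f$ in averaged traces of holonomies such that $t=cs+f$ has the following property. Along every trajectory, constant or not, whose two limits have the same weight $n$, the lift of $t$ differs from $n$ by less than $1/8$.
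\end{lemma}
\begin{proof}
Trajectories between points of weight zero have index at most seven, and they can break only at points of weight zero. Their slices therefore form a compact set. This set projects injectively to $\B(Y)$, because a slice determines its trajectory and each critical point has exactly one lift of weight zero. Hence the lift of $cs$ is a continuous real function on the image. Averaged traces of holonomies separate the points of $\B(Y)$, so the Stone--Weierstrass theorem provides $f$.
\end{proof}

Let $\psi$ be a smooth function of integral one, positive on $(-1,1)$ and zero elsewhere. For a connection on $X_T$ or $\R\times Y$ put
\[
\tau(A)=\int\psi(s)\,t(A|_{\{s\}\times Y})\,ds\ \in\ \R/\Z ,
\]
using a lift of $t$ which is continuous in $s$. The homotopy class of $\tau$ is $\pm c_2(\mathbb E)/[Y]$, where $\mathbb E$ is the universal bundle. For $c\in[\frac14,\frac34]$ we define
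\[
N=\{[A]\in M_1\mid \Hol_\gamma(A)=1,\ \tau(A)=c\},
\]
a space of expected dimension four. For large $T$ we have $\tau\neq c$ on $M_0$.

\section{Moduli spaces of $PU(2)$ monopoles}
In this section $T$ is large and fixed, and $X=X_T$. We show that $\#M_{SW}(X)$ is, up to sign, the number of instantons in $N$ with a harmonic spinor.

\subsection{The equations}
For a section $\Psi$ of $S^+\otimes E_\kappa$, let $\mu(\Psi)$ be the component of $\Psi\Psi^*$ which is trace-free on both factors. It satisfies $\langle\mu(\Psi)\Psi,\Psi\rangle\geq c_0|\Psi|^4$ with $c_0>0$. Let $\chi:X\to[0,1]$ vanish near the arc $I$ and equal one outside a set of small volume. Suppressing Clifford multiplication, we consider
\begin{equation}\label{eq}
D_A\Psi=p_1(A,\Psi),\qquad F_A^++\pi(A)-\chi\,\mu(\Psi)=p_2(A,\Psi).
\end{equation}
Configurations are of class $L^2_l$ with $l\geq3$. The circle acts on them by multiplying the spinor.

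\begin{definition}
A perturbation $p=(p_1,p_2)$, defined for all $\kappa$ at once, is \emph{tame} if it is smooth with compact derivative, is equivariant for the gauge group and the circle, and has the following properties.
\begin{enumerate}
\item It vanishes on a neighbourhood of $I$ and does not depend on the restriction of $(A,\Psi)$ to that neighbourhood.
\item It is uniformly bounded in $L^\infty$.
\item It is continuous, as a map to $L^2$, under local $C^0$ convergence away from finitely many points with bounded spinors.
\item For small $\norm{\Psi}_{L^4}$ it equals $(K(A)\Psi,0)$. Here $K(A)$ is a bounded complex linear operator on $L^2$ which is continuous in $A$ in the sense of (3), and which is zero near the reducible flat connections in the same sense.
\end{enumerate}
\end{definition}

We assume that $p$ is tame and $\norm{p}_{L^\infty}\leq1$. The moduli space $\M_\kappa$ of solutions of (\ref{eq}) has expected dimension $6\kappa$, since $D_A$ has complex index $-\kappa$. The fixed points of the circle are the instantons, with $\Psi=0$, and the \emph{abelian monopoles}, for which $A$ splits the bundle into two line bundles and $\Psi\neq0$ lies in one summand; see \cite{Z}. Abelian monopoles occur only for $\kappa=0$. On all other points $S^1/\{\pm1\}$ acts freely.

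\subsection{Compactness}
\begin{proposition}\label{compact}
If $\{\chi<1\}$ has sufficiently small volume, then $\Psi$ and $F_A^+$ are bounded in $L^\infty$ on all the spaces $\M_\kappa$. These spaces are empty for $\kappa\ll0$. Every sequence in $\M_\kappa$ has a subsequence converging in the sense of Uhlenbeck to a point of $\M_{\kappa-n}\times\operatorname{Sym}^n(X)$ for some $n\geq0$.
\end{proposition}
\begin{proof}
The integrated Weitzenb\"ock formula gives
\[
\norm{\nabla_A\Psi}_{L^2}^2+c_0\int\chi|\Psi|^4\leq C\,(1+\norm{\Psi}_{L^2}^2),
\]
with $C$ independent of $\chi$. By the inequalities of H\"older, Sobolev and Kato, the integral of $|\Psi|^2$ over $\{\chi<1\}$ is at most a small multiple of $\norm{\nabla_A\Psi}_{L^2}^2+\norm{\Psi}^2_{L^2}$. The integral over $\{\chi=1\}$ is absorbed by the quartic term. So $\nabla_A\Psi$ is bounded in $L^2$ and $\Psi$ in $L^4$.

Now pair the Weitzenb\"ock formula with $|\Psi|^{2k}\Psi$. The term containing $\mu$ has the favourable sign, and the inhomogeneous term is $D_A^*$ of a bounded section. Moser iteration therefore bounds $\Psi$ in $L^\infty$, and the second equation bounds $F_A^+$. The Chern--Weil formula then bounds $\kappa$ from below and $\norm{F_A}_{L^2}$ from above. Uhlenbeck's compactness and removable singularity theorems apply as in \cite{K,Z}, and the limit solves (\ref{eq}) by property (3).
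\end{proof}

\begin{lemma}\label{kernel}
Let $A_n$ converge to $A$ in the sense of Uhlenbeck, with $F^+_{A_n}$ bounded in $L^\infty$. If each $D_{A_n}-K(A_n)$ has a kernel, then so does $D_A-K(A)$.
\end{lemma}
\begin{proof}
Take kernel elements $\phi_n$ of unit $L^2$ norm. The Weitzenb\"ock formula bounds $\nabla_{A_n}\phi_n$ in $L^2$, and hence $\phi_n$ in $L^4$. Thus no $L^2$ mass is lost at the bubble points. A subsequence converges to a non-zero solution of class $L^2_1$ on the punctured manifold, and this extends over the punctures.
\end{proof}

In particular, by Proposition \ref{metric}, monopoles with $\Psi\neq0$ cannot converge to a reducible flat connection.

\subsection{Transversality in the lower strata}
\begin{proposition}\label{trans}
There are arbitrarily small tame perturbations with the following properties.
\begin{enumerate}
\item $\M_\kappa$ is empty for $\kappa<0$.
\item $\M_0$ consists of $M_0$ and finitely many abelian monopoles.
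\item At the abelian monopoles and at the points of $M_0^*$, the deformation operator of (\ref{eq}) is invertible and $\Hol_\gamma\neq1$.
\end{enumerate}
The signed number of abelian monopoles is $\#M_{SW}(X)$.
\end{proposition}
\begin{proof}
\emph{Step 1: perturbations near a solution $m_0=(A_0,\Psi_0)$ with $\Psi_0\neq0$.}
Let $X^\circ$ be the complement of a thin open neighbourhood of $I$. A gauge transformation, finite or infinitesimal, with bounded derivative on $X\setminus I$ extends over $I$. So if the neighbourhood is thin enough, restriction to $X^\circ$ does not enlarge the stabiliser of $m_0$ in the product of the gauge group and the circle. It is also injective, modulo gauge, on the kernel of the deformation operator. We may assume further that sections supported in $X^\circ$ span the cokernel.

For a configuration $m=(A,\Psi)$ on any $E_\kappa$, let $g=g(m)$ minimise
\[
\int_{X^\circ}|\nabla g|^2+|g\Psi_0-\Psi|^2
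\]
among the quaternion linear maps from the bundle of $m_0$ to $E_\kappa$. Here $\nabla$ is induced by $A_0$ and $A$. This is a linear Neumann problem. By Kato's inequality it is coercive uniformly in $A$, and $\norm{g}_{L^\infty}\leq C\norm{\Psi}_{L^4}$. The minimiser depends smoothly and equivariantly on $m$, and $g(m_0)=1$. Sections vanishing near a finite set are dense in $L^2_1$. Hence, under the convergence in property (3), the minimal values converge and $g$ and $\nabla g$ converge in $L^2$.

Put $\xi(m)=(g^*\nabla g,\ g^*\Psi-\Psi_0)\in L^2(X^\circ)$. This map is gauge invariant. It vanishes exactly when $m$ is gauge equivalent to $m_0$ over $X^\circ$, and the kernel of its derivative at $m_0$ consists of the directions which are pure gauge over $X^\circ$. Let $e$ be an affine map of finite rank from $L^2(X^\circ)$ to the sections of the target bundle of (\ref{eq}) at $m_0$ with support in $X^\circ$. Consider
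\[
m\longmapsto\zeta_1(\norm{\xi(m)}^2_{L^2})\ \zeta_2(\norm{\Psi}_{L^4}^4)\ g(m)\cdot e(\xi(m)).
\]
Here $g$ acts by multiplication on spinors and by $g(\cdot)g^*$ on endomorphisms. The $\zeta_i$ are compactly supported cut-off functions, equal to one near $m_0$, and $\zeta_1$ has small support. The expression vanishes when $\Psi$ is small, and its average over the circle is tame.

If $m_0$ lies on a free orbit and $e$ is constant, then the value of the average at $m_0$ is close to a positive multiple of $e$. So these perturbations span the cokernel. If $m_0$ is abelian, then $\xi$ is already equivariant for the circle. We then obtain the invariant part of the cokernel as values, and every equivariant linear map from kernel to cokernel as a derivative.

\emph{Step 2: perturbations near $A_0\in M_0^*$.}
Let $g_i$ be orthonormal Neumann eigensections of $\nabla^*\nabla$ in the same bundle of maps over $X^\circ$, with eigenvalues $\nu_i$. For a smoothing operator $k$ of finite rank supported in $X^\circ$ put
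\[
K(A)\Psi=\sum_i\zeta_1(\nu_i)\,g_i\,k(g_i^*\Psi).
\]
Kato's inequality bounds the number of terms and the $L^\infty$ norms of the $g_i$. Continuity follows as in Step 1. If $\zeta_1$ has small support, then $K(A_0)$ is a positive multiple of $k$, and $K$ vanishes near the rest of $M_0$. Multiplication by $\zeta_2(\norm{\Psi}^4_{L^4})$ gives a tame perturbation. Since $D_{A_0}$ has index zero, a small generic $k$ makes $D_{A_0}-K(A_0)$ invertible.

\emph{Step 3: induction.}
For $\kappa<0$ all orbits in $\M_\kappa$ are free and the expected dimension is negative. The lowest non-empty level is compact, so finitely many perturbations from Step 1 and Sard's theorem make it empty. By Proposition \ref{compact}, emptiness of all levels up to a given one persists under small perturbations. We can therefore proceed upwards and obtain (1). Now $\M_0$ is compact, and we apply Step 2 at each point of $M_0^*$.

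The abelian monopoles form a compact set by Lemma \ref{kernel}. Using Step 1, we first make them regular as solutions of the abelian equations, so that they are finite in number. We then make the normal part of their deformation operators, which has index zero, invertible. A perturbation whose value is the linearised equation applied to $(a,0)$ moves a monopole in the direction $(a,0)$. Taking $a$ abelian and supported in $W$, with $\int_\gamma a\neq0$, we achieve $\Hol_\gamma\neq1$. The free orbits in $\M_0$ now form a compact set. Its quotient has expected dimension $-1$, so a last perturbation removes it.

On abelian configurations $\pi$ vanishes, and (\ref{eq}) is the Seiberg--Witten system with quadratic term multiplied by $\chi$. During the linear homotopy from $(\chi,p)$ to $(1,0)$ the solutions remain bounded, and they stay away from $\Psi=0$ by Lemma \ref{kernel}. Their signed number is thus $\#M_{SW}(X)$.
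\end{proof}

We fix such a perturbation. By Lemma \ref{kernel}, the space of pairs $([A],[\phi])$, where $[A]\in M_1$ and $[\phi]$ is a line in the kernel of $D_A-K(A)$, is compact. It has expected dimension four.

\begin{definition}
The \emph{jumping number} $j$ is the signed number of these pairs with $\Hol_\gamma(A)=1$ and $\tau(A)=c$.
\end{definition}

By compactness, $j$ does not depend on $c$. For the rest of this section we choose $c$ different from the values of $\tau$ at the abelian monopoles.

\subsection{Local models around the ideal monopoles}
Let $m_0$ be an abelian monopole or a point of $M_0^*$. Suppose that a sequence in $\M_1$ with $\Hol_\gamma=1$ and $\tau=c$ converges to $(m_0,x)$. Then $x\in\gamma$, because $\Hol_\gamma(m_0)\neq1$. Also $x\in[-1,1]\times Y$, because $\tau(m_0)\neq c$. Hence $x\in I$.

Let $U$ be a small neighbourhood of $I$ of the form (interval)$\,\times\,$(ball). Let $G$ be the space of triples $(x,\sigma,\pm q)$, where $x\in U$, the scale $\sigma>0$ is small, and $q:S^+_x\to(E_0)_x$ is an $SU(2)$ isomorphism. Let $\Xi\to G$ be the line bundle with total space $\{(x,\sigma,q,z)\mid z\in\C\}$ modulo $(q,z)\sim(-q,-z)$.

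\begin{lemma}\label{model}
If $m_0\in M_0^*$, then the part of $\M_1$ near $\{m_0\}\times I$ consists of instantons and is parametrised by $G$. If $m_0$ is abelian, then it is parametrised by the zero set of an equivariant section of $\Xi$. In the latter case $\omega\in S^1$ acts by
\[
(q,z)\mapsto(\operatorname{diag}(\omega^{-1},\omega)\,q,\ \omega z).
\]
\end{lemma}
\begin{proof}
On $U$ the equations are $F_A^+=0$ and $D_A\Psi=0$, and the equations elsewhere do not involve the restriction to $U$. Both equations on $U$ are conformally invariant. The problem is therefore one of gluing over the connected sum $X\#S^4$, and the construction of \cite{D86} and \cite[Section 7.2]{DK} applies. The only addition on the neck is a linear Dirac equation, whose operator on the cross-section $S^3$ is invertible.

Every nearby solution arises from this construction. For the connection this is the usual statement about instantons. The spinor is bounded in $L^\infty$ and has conformal weight $3/2$. So it decays exponentially along the neck and is $O(\sigma^{3/2})$ on $S^4$.

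The two summands are thus $m_0$, which is rigid and unobstructed, and the standard instanton with zero spinor. The anti-self-duality equation is unobstructed at the standard instanton. Its Dirac operator has no kernel and a one-dimensional cokernel, on which the automorphism $-1$ acts by $-1$. This gives $G$ and the obstruction bundle $\Xi$. If $m_0\in M_0^*$, then $\Psi=0$ by Lemma \ref{kernel}, and only the gluing of instantons remains. If $m_0$ is abelian, then multiplying its spinor by $\omega$ is undone by the gauge transformation $\operatorname{diag}(\omega^{-1},\omega)$. This gives the stated action.
\end{proof}

\begin{lemma}\label{degree}
For small $\sigma$ and any $q$, the map $x\mapsto(\Hol_\gamma,\tau)$ on $U$ has degree $\pm1$ over $(1,c)$, with a universal sign.
\end{lemma}
\begin{proof}
Write $x=(s,y)$. As $\sigma\to0$, the Chern--Simons function of the slices drops by one at $s$, while the averaged holonomies converge. So $\tau$ converges to $\tau(m_0)-\int_s^\infty\psi$, which passes through $c$ exactly once. For $y$ on the boundary of the ball, $\Hol_\gamma$ converges to $\Hol_\gamma(m_0)\neq1$. For fixed $s$, the degree of $\Hol_\gamma$ on the ball is the relative second Chern number of the universal bundle over (ball)$\,\times\,\gamma$. This is $\pm1$, because the centre of the instanton of charge one crosses $\gamma$ once.
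\end{proof}

\subsection{Orientations and the one-dimensional cobordism}
We orient the determinant line of (\ref{eq}) by the instanton orientation and the complex orientation of the Dirac operator. This is compatible with the gluing in Lemma \ref{model}, since the instanton orientation for $\kappa=1$ is defined by adding an instanton.

Over the connected space of abelian configurations, the deformation operator is the sum of the Seiberg--Witten operator and a complex linear operator. At the trivial configuration the latter is a sum of complex operators of index zero, and both theories are oriented there by the homology orientation. Hence the sign of an abelian monopole as a point of $\M_0$ is its Seiberg--Witten sign, up to a universal sign.

\begin{proposition}\label{cobordism}
We have $j=\pm\#M_{SW}(X)$, with a universal sign.
\end{proposition}
\begin{proof}
Write $\Psi=b\phi$ with $b\geq0$ and $\norm{\phi}_{L^2}=1$, and divide the Dirac equation by $b$. For small $b$ it becomes $(D_A-K(A))\phi=0$. Consider the solutions $(A,b,\phi)$ on $E_1$ with $\Hol_\gamma=1$ and $\tau=c$, modulo the gauge group and the circle. All connections on $E_1$ are irreducible, so the action is free modulo the diagonal $\pm1$. The quotient has expected dimension $6-4-1=1$, and its boundary $\{b=0\}$ has count $j$.

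By Propositions \ref{compact} and \ref{trans}, a divergent sequence has a subsequence converging to some $(m_0,x)$ with $m_0\in\M_0$. By Lemma \ref{kernel}, the spinor of $m_0$ is non-zero, so $m_0$ is abelian. We cut off the corresponding end at a small scale $\sigma$ in the model of Lemma \ref{model}.

The quotient of this level of $G$ by the circle is $U\times S^2$, and $\Xi$ descends to the Hopf line bundle on $S^2$ or its dual. By Lemma \ref{degree}, the two constraints cut out a cycle of degree $\pm1$ over $S^2$. The obstruction section therefore has $\pm1$ zeros on this cycle. The sign is that of $m_0$ times a universal sign. Counting the boundary of the resulting compact oriented one-manifold proves the proposition.
\end{proof}

\section{The jumping number and Floer homology}
From here on only instantons and the linear Dirac equation occur. We compare $W$ with the product cobordism, using for both the same metric and perturbation on $Y$, the same function $t$ and the same loci $V_i$. We write
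\[
a\doteq b
\]
if $a-b$ takes the same value for $W$ and for the product.

The remaining choices are made in the following order. We take a large number $L$, a generic $c\in[\frac14,\frac34]$ and a large generic number $R$, all common to the two cobordisms. Then we take $T$ large, and finally $K$ small. The band centred at $s=-L$ is called the \emph{marked band}. Let $V$ be the set of connections whose restriction to the marked band lies in $V_1$.

\subsection{The ends of $N$}
A bubble in $N$ must lie in $[-1,1]\times Y$, since $\tau\neq c$ on $M_0$. So the function
\[
r(A)=\int_{[-2,2]\times Y}|F_A|^4
\]
is proper on $N$. Let $M(\theta,\theta)$ be the five-dimensional space of trajectories from $\theta_8$ to $\theta_0$, and let $N_Y\subset M(\theta,\theta)$ be the four-manifold $\{\tau=c\}$.

Gluing a trajectory in $M(\theta,\theta)$ to the trivial connection on $W$ is unobstructed. The gluing parameter lies in $SU(2)$, and the condition $\Hol_\gamma=1$ determines it. Thus every compact part of $N_Y$ is identified, for large $T$, with a part of $N$.

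\begin{lemma}\label{ends}
The set $N\cap\{r\geq R\}$ is a disjoint union $N_\theta\sqcup N_*$. Outside $[-2,2]\times Y$, the connections in $N_\theta$ are locally close to the trivial connection, and those in $N_*$ are close to a point of $M_0^*$. On $N_\theta$ the operator $D_A$ is injective. The boundary of $N_\theta$ is obtained by gluing from the closed three-manifold $N_Y\cap\{r=R\}$.
\end{lemma}
\begin{proof}
If $r$ and $T$ tend to infinity along a sequence, then a bubble forms in $[-1,1]\times Y$, and what remains is a loop with $\kappa=0$. This gives the decomposition.

Suppose that such a sequence lies in $N_\theta$ and carries non-zero harmonic spinors. Divide $X_T$ into $W$ and pieces of neck of unit length, and normalise so that the largest $L^2$ norm on a piece is one. As in Lemma \ref{kernel}, we obtain in the limit a non-zero bounded harmonic spinor for the trivial connection on $W^+$ or $\R\times Y$. It decays exponentially, since the Dirac operator of $Y$ is invertible. This contradicts Proposition \ref{metric}.

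Finally fix $R$ and let $T\to\infty$ in $\partial N_\theta$. The limit has no bubble and no irreducible junction, and it is non-constant on the central band. So it is a single trajectory in $M(\theta,\theta)$ together with the trivial connection on $W^+$.
\end{proof}

Let $N_0$ be the compact four-manifold obtained from $N$ by removing the interior of $N_\theta$, and by cutting off the end at each point of $M_0^*$ at a small scale in the model $G$. The locus $V$ misses $N_*$ by (\ref{avoid}), and it misses $\partial N_\theta$ for dimensional reasons. Hence
\[
P=\#(N_0\cap V)
\]
is defined. By Lemmas \ref{kernel} and \ref{ends}, all instantons counted by $j$ lie in the interior of $N_0$.

\subsection{Index computations}
For a compact oriented four-manifold $S$ parametrising connections on $E_1$, let $j(S)$ be the signed number of points at which $D_A-K(A)$ has a kernel. Let $P(S)=\#(S\cap V)$. We assume that neither kind of point lies on $\partial S$.

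\begin{lemma}\label{closed}
If $S$ is closed and $\tau|_S$ lifts to $\R$, then $24\,j(S)=P(S)$.
\end{lemma}
\begin{proof}
The obstruction to the existence of a universal $SU(2)$ bundle is torsion. After replacing $S$ by a manifold bordant to a multiple of it, with $\tau$ still lifting, we may assume that such a bundle $\mathbb E\to S\times X_T$ exists. Let $x\in H^4(S;\Q)$ be the restriction of $c_2(\mathbb E)$ to $S\times\{\text{point}\}$.

The K\"unneth components of $c_2(\mathbb E)$ are $x$, the slant products with $[\gamma]$ and $[Y]$, and the instanton number $1$. The slant product with $[Y]$ vanishes by assumption. Hence $c_2(\mathbb E)^2[S\times X_T]=2x[S]$. We have $\ch(\mathbb E)=2-c_2+\frac1{12}c_2^2$ and $\hat A(X_T)=1$. The index theorem for families gives $\ch_1(\Ind D)=0$ and $\ch_2(\Ind D)=x/6$. For a family of index $-1$, Porteous' formula yields
\[
j(S)=c_2(-\Ind D)[S]=\tfrac16\,x[S].
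\]
On the other hand $P(S)=4x[S]$.
\end{proof}

\begin{proposition}\label{index}
There is a universal rational number $a_0$ with $24\,j\doteq P+a_0\,\#M_0^*$.
\end{proposition}
\begin{proof}
We close up a multiple of $N_0$ by caps whose contributions we can control.

\emph{The boundary at $A_0\in M_0^*$.} By Lemma \ref{degree} it is bordant in $G$ to one copy of the space $SO(3)$ of gluing parameters, with the sign of $A_0$ up to a universal sign. By cutting off, we deform this family as follows. Outside a small ball it equals $A_0$, flattened near that ball. Inside, it is a rescaled copy of a fixed family of framed connections on $\R^4$ which are trivial outside the unit ball and close to the standard instanton.

The space of all framed connections of charge one that are trivial outside the unit ball is homotopy equivalent to a component of $\Omega^3SU(2)$, which is rationally acyclic. So a multiple of the fixed family bounds an oriented four-manifold in this space. We choose one such manifold once and for all, and graft it into the small ball to obtain the cap.

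The cap misses $V$ by (\ref{avoid}). The operator $D_{A_0}-K(A_0)$ is invertible, and $K$ does not see the ball. By linear gluing \cite[Section 7.1]{DK}, for a small enough ball no kernel appears during the deformation, and the jumping number of the cap equals that of the corresponding family on $S^4$. It is therefore a universal number times the sign of $A_0$.

\emph{The boundary $\partial N_\theta$.} By Lemma \ref{ends} and cutting off, a small deformation takes it to a family which is the same for both cobordisms. This family lies in the space $\B_Y$ of connections which are trivial outside $[-L',L']\times Y$ and have $\Hol_\gamma=1$, where $L'$ is large and independent of $T$.

The framed version of $\B_Y$ is a component of the space of based maps from the reduced suspension of $Y$ to $BSU(2)$. That suspension is a homotopy four-sphere. So $\B_Y$ has the rational homology of $BSO(3)$, and a multiple of our family bounds an oriented four-manifold in it. We use the same manifold as a cap for both cobordisms. By general position it is irreducible on the marked band. Its intersection number with $V$ does not involve $W$. Its jumping number for large $T$ is that of the same family on $\R\times Y$, by linear gluing and the invertibility of the Dirac operator on $W^+$.

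\emph{Conclusion.} The caps lie in spaces with $H^1=0$, so $\tau$ lifts to $\R$ on each of them. On the corresponding boundary of $N_0$ the curvature is concentrated near one point. As in the proof of Lemma \ref{degree}, the lift can then take only one value in $c+\Z$. It is therefore constant on that boundary. Hence $\tau$ lifts on the closed manifold, and Lemma \ref{closed} gives the result.
\end{proof}

\subsection{A trace formula}
Let $Q=\{[A]\in M_1\cap V\mid\tau(A)=c\}$, a space of expected dimension three. The number $P$ counts the points of $Q$ with $\Hol_\gamma=1$ outside $N_\theta$. We first describe the limits of $Q$ as $T\to\infty$. In such a limit the marked and the central band lie on one trajectory.

\begin{lemma}\label{types}
For large $L$, every such limit without a bubble is of one of the following types.
\begin{enumerate}
\item[(i)] The trivial connection on $W^+$ and one trajectory from $\theta$ to $\theta$.
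\item[(ii)] An instanton of index zero on $W^+$ from $\theta$ to a critical point of degree $5$, and one trajectory from there to $\theta$. As $L\to\infty$, this trajectory breaks into one counted by $v_1$ and one counted by $\delta_1$.
\item[(iii)] A loop which stays away from $\theta$, on $W$ and on every band, uniformly in $L$.
\end{enumerate}
A limit with a bubble is otherwise trivial.
\end{lemma}
\begin{proof}
A bubble must lie in $[-1,1]\times Y$, and then the marked band converges to a critical point. By (\ref{avoid}) this critical point is $\theta$. This proves the last statement.

Now take a sequence of loops without bubbles for which $L\to\infty$, and pass to a limit again. If a bubble forms, then the rest is trivial by the same argument, so the loops were eventually of type (i). If the limit does not meet $\theta$, they were of type (iii).

Otherwise the non-trivial pieces of the limit form a chain from $\theta_8$ to $\theta_0$ of total index $5$. Its starting point and its irreducible junctions all have weight zero. By Lemma \ref{weight}, the central band lies on the last trajectory of the chain. The marked band either converges to $\theta$ or lies on an earlier trajectory, which must have index at least four.

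Suppose the piece on $W^+$ is non-trivial. Then it precedes the marked band in the chain, so the marked band does not converge to $\theta$. The indices must be $0$, $4$ and $1$, which is type (ii). Suppose instead that the piece on $W^+$ is trivial. By the index count no trajectory lies strictly between $W^+$ and the marked band, and none follows the central one. So the loops were eventually of type (i).
\end{proof}

For $T\gg L$ the points near type (i) contribute $\#(N_Y\cap\{r\leq R\}\cap V)$ to $P$. This is the same for both cobordisms. The other points of $Q$ form a closed three-manifold $Q'$. The number of points of $Q'$ with $\Hol_\gamma=1$ is $\pm c_2(\mathbb E)[Q'\times\gamma]$. Hence, with a universal sign,
\begin{equation}\label{PQ}
P\doteq\pm\tfrac14\,p_1(\operatorname{ad}\mathbb E)[Q'\times\gamma].
\end{equation}

We need one more operator. Let $k$, of degree $-7$, count the trajectories of index seven between irreducibles whose central band lies in $V_1$, together with a band lying in $V_0$. With a suitable sign in its definition,
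\begin{equation}\label{relk}
(dk+v_0v_1)+(kd-v_1v_0)=0\qquad\text{on }C_6 .
\end{equation}
To see this, count the ends of the corresponding one-manifold in index eight. The first bracket counts the ends at which a trajectory escapes to $+\infty$, and the second those at which one escapes to $-\infty$. A trajectory from degree $6$ to degree $-2$ cannot break at $\theta$. A bubble would leave a constant irreducible trajectory, and would miss one of $\R\times Y_0$ and $\R\times Y_1$, which we may take to have disjoint closures. This is excluded by (\ref{avoid}).

\begin{proposition}\label{trace}
With a universal sign, $P\doteq\pm\frac12\Theta$, where
\[
\Theta=\sum_{i=3}^6(-1)^i\tr(\ell v_0v_1\,|\,C_i)+\tr(dk\ell\,|\,C_6)-\tr(v_1\eta d\,|\,C_7)-\delta_1v_1\Delta_2 .
\]
\end{proposition}
\begin{proof}
On the part of $Q'$ of type (iii), the restrictions to $W$ and to all bands are irreducible. So $-p_1$ is represented there by the pairs $([A],z)$, with $z\in\gamma$, at which the moving sections of Section \ref{floer} are dependent.

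Let $L\to\infty$ with $T\gg L$. In the limit of such pairs, the marked band lies on a trajectory of index at least four. The central band lies on a later non-constant trajectory, which we call central. The condition at $z$ requires three further dimensions on one of these two trajectories or on $W^+$, or else a separate trajectory of index four. The total index is eight, so the last case does not occur and there are no other pieces. The possible indices and the corresponding operators are as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
 & marked trajectory & central trajectory & piece on $W^+$\\ \hline
(a) & $4$,\ \ $v_1$ & $4$,\ \ $v_0$ & $0$,\ \ $\ell$\\
(b) & $4$,\ \ $v_1$ & $1$,\ \ $d$ & $3$,\ \ $\eta$\\
(c) & $7$,\ \ $k$ & $1$,\ \ $d$ & $0$,\ \ $\ell$
\end{tabular}
\end{center}
These configurations are cut out transversally. Each glues in two ways, as all its junctions are irreducible. The only remaining parameter is the translation of the central trajectory, and it is fixed by $\tau=c$. If this trajectory runs from $\alpha$ to $\beta$, then the signed number of solutions is $n(\alpha)-n(\beta)$ by Lemma \ref{weight}. In index one this number is $1$ if $\deg\alpha\equiv7 \pmod 8$ and $0$ otherwise. In index four it is $1$ if $\deg\beta\equiv3,4,5,6 \pmod 8$ and $0$ otherwise.

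For type (ii) the central trajectory runs from degree $1$ to $\theta_0$, so the difference of weights is $1$. Each triple counted by $\Delta_2$, $v_1$ and $\delta_1$ gives, algebraically, one component of $Q'$, namely the space $SU(2)$ of gluing parameters at $\theta$. This is the double cover of the space $SO(3)$ which produces the term $\Delta_2\delta_1$ in (\ref{relW}). So the factor two appears here as well.

It remains to compare signs. Drop the condition $\tau=c$, so that the central trajectory is free to slide, and cut the loop open at $\alpha$. This changes the orientation by $(-1)^{\deg\alpha}$. In cases (a), (b) and (ii) we obtain the ends counted by the first bracket of (\ref{relW}), followed by a rigid trajectory of even index counted by $v_1$. These cases therefore contribute twice the supertrace of
\[
v_1(\ell v_0+\eta d+\Delta_2\delta_1),
\]
with each term weighted by $n(\alpha)-n(\beta)$, up to one universal sign. This gives the first, third and fourth terms of $\Theta$.

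Cut the loop at $\beta$ instead. In cases (a) and (c) we obtain the ends counted by the first bracket of (\ref{relk}), preceded by a rigid instanton counted by $\ell$. These cases contribute twice the weighted supertrace of $(v_0v_1+dk)\ell$, again up to one universal sign. The two descriptions orient the same determinant lines in case (a), where $\deg\alpha\equiv\deg\beta\pmod 2$. So the two universal signs agree, and we obtain the second term of $\Theta$. The proposition now follows from (\ref{PQ}).
\end{proof}

\subsection{Evaluation of the trace}
\begin{proposition}\label{algebra}
We have $\Theta\doteq32\Lef(\ell\,|\,H)$.
\end{proposition}
\begin{proof}
\emph{Step 1: the terms containing $k$ and $\eta$.}
Let $B_i\subset C_i$ be the boundaries. The maps $v_i$ take $B_2$ to $B_6$ and $B_6$ to $B_2$. By (\ref{relk}), (\ref{relv}) and (\ref{relW}),
\begin{align*}
\tr(dk\ell\,|\,C_6)&=\tr(dk\ell\,|\,B_6)=\tr(v_1v_0\ell-v_0v_1\ell\,|\,B_6),\\
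\tr(v_1\eta d\,|\,C_7)&=\tr(v_1d\eta\,|\,B_6)=\tr(v_1v_0\ell-v_1\ell v_0\,|\,B_6).
\end{align*}
The first minus the second equals
\begin{equation}\label{bdry}
\tr(\ell v_0v_1\,|\,B_2)-\tr(\ell v_0v_1\,|\,B_6).
\end{equation}

\emph{Step 2: the term containing $\Delta_2$.}
By (\ref{relv}), either $\delta_2$ is a boundary or $\delta_1$ vanishes on cycles. In each case we correct $v_0$ to a chain map $u$, making the same choice for both cobordisms.

In the first case write $\delta_2=de$ and put $u=v_0-e\delta_1$. By (\ref{reld}), $z=\Delta_2+\ell e-e$ is a cycle. We have
\begin{equation}\label{caseA}
\tr(\ell v_0v_1\,|\,C_5)+\delta_1v_1\Delta_2=\tr(\ell uv_1\,|\,C_5)+\delta_1v_1z+\delta_1v_1e .
\end{equation}
On homology, (\ref{reld}) and (\ref{relW}) give
\[
\delta_1\ell=\delta_1,\qquad u\ell-\ell u=z\delta_1 .
\]
Therefore, as functionals on $H$,
\begin{equation}\label{tri}
\delta_1u^n\ell=\delta_1u^n+\sum_{i=0}^{n-1}(\delta_1u^iz)\,\delta_1u^{n-1-i}.
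\end{equation}

We claim that $\delta_1u^iz=0$ for all $i$. Let $q$ be the monic polynomial of least degree with $\delta_1q(u)=0$ on $H$. If $i$ is minimal with $\delta_1u^iz\neq0$, then $i<\deg q$. By (\ref{tri}), $0=\delta_1q(u)\ell=\delta_1\tilde q(u)$ for a non-zero polynomial $\tilde q$ of degree $\deg q-1-i$. This contradicts the minimality of $q$ and proves the claim.

In particular $\delta_1v_1z=\delta_1uz=0$. Moreover $\widehat H=\bigcap_n\ker(\delta_1u^n)$, the map $u$ restricts to the $u$-map of Proposition \ref{froyshov}, and by (\ref{tri}) $\ell$ is the identity on $H/\widehat H$.

In the second case write $\delta_1=\phi d$ and put $u=v_0+\delta_2\phi$. By (\ref{reld}), $\delta_1v_1\Delta_2=\phi v_1(\delta_2-\ell\delta_2)$. Hence
\begin{equation}\label{caseB}
\tr(\ell v_0v_1\,|\,C_4)-\delta_1v_1\Delta_2=\tr(\ell uv_1\,|\,C_4)-\phi v_1\delta_2 .
\end{equation}
On homology $\ell\delta_2=\delta_2$ and $u\ell-\ell u=\delta_2z'$, where $z'=\Delta_1+\phi\ell-\phi$ is a cocycle. The transpose of the preceding argument shows that $\ell$ is the identity on the span of the classes $u^n\delta_2$. The quotient of $H$ by this span is $\widehat H$, with its $u$-map.

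\emph{Step 3: passing to homology.}
The last terms of (\ref{caseA}) and (\ref{caseB}) do not involve $W$. The map $\ell uv_1$ commutes with $d$ on $C_3,\dots,C_7$, and it equals $\ell v_0v_1$ on $B_2$ and $B_6$. The alternating sum of its traces on $C_3,\dots,C_6$ therefore differs from the corresponding sum on homology by the negative of (\ref{bdry}). Also $v_1$ and $u$ induce the same map on $H_3,\dots,H_6$. Thus
\[
\Theta\doteq\sum_{i=3}^6(-1)^i\tr(\ell u^2\,|\,H_i)\doteq\sum_{i=3}^6(-1)^i\tr(\ell u^2\,|\,\widehat H_i).
\]
The second step uses that $\ell$ is the identity on the part of $H$ complementary to $\widehat H$ described in Step 2.

On $\widehat H$ the map $u^2-64$ is nilpotent and commutes with $\ell$, so $\tr(\ell u^2)=64\tr(\ell)$ in each degree. Furthermore $u:\widehat H_i\to\widehat H_{i-4}$ is an isomorphism commuting with $\ell$. The last sum is therefore $32\Lef(\ell\,|\,\widehat H)\doteq32\Lef(\ell\,|\,H)$.
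\end{proof}

\section{The main Theorem and its proof}
\begin{theorem}\label{main}
Let $X$ be a smooth, closed, oriented and homology oriented four-manifold with the integral homology of $S^1\times S^3$. Suppose that a generator of $H_3(X;\Z)$ is represented by a smoothly embedded integral homology sphere. Then
\[
\lsw(X)=-\lfo(X).
\]
\end{theorem}

\subsection{Proof of the Theorem}
Cutting along the homology sphere $Y$ gives a homology cobordism $W$ with $X=X_W$. By Propositions \ref{cobordism}, \ref{index}, \ref{trace} and \ref{algebra},
\[
\pm24\,\#M_{SW}(X_T)\doteq\pm16\Lef(\ell\,|\,H)+a_0\,\#M_0^*,
\]
with universal signs. By (\ref{lef}), the right-hand side is a universal multiple of $\lfo(X_W)$. By Proposition \ref{metric}, $\#M_{SW}(X_T)\doteq\lsw(X_W)$. In view of (\ref{product}), there is thus a universal rational number $a$ such that
\begin{equation}\label{universal}
\lsw(X_W)+\lambda(Y)=a\,\bigl(\lfo(X_W)-\lambda(Y)\bigr)
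\end{equation}
for all $Y$ and $W$.

One example determines $a$. The Brieskorn sphere $Y=\Sigma(2,3,13)$ has $\lambda(Y)=-2$. It is the double cover of $S^3$ branched along a Montesinos knot of signature $8\bar\mu(Y)=0$; see \cite{Sav}. For the mapping torus of the covering involution of such a homology sphere, both $\lfo$ and $-\lsw$ equal one eighth of the signature of the knot \cite{RS,LRS2}. So (\ref{universal}) reads $-2=2a$. Hence $a=-1$, and (\ref{universal}) is the assertion. \qed

\subsection{Consequences}
Let $\rho$ denote the Rohlin invariant. By \cite[Theorem A]{MRS}, $\lsw(X_W)\equiv\rho(Y)\pmod2$. We obtain the conjecture of Furuta and Ohta for our manifolds.

\begin{corollary}\label{FOconj}
For every homology cobordism $W$ from an integral homology sphere $Y$ to itself, $\lfo(X_W)\equiv\rho(Y)\pmod 2$.
\end{corollary}

\begin{corollary}
Let $Z$ be a smooth homology cobordism between integral homology spheres of Rohlin invariant one. Then $\pi_1(Z)$ has an irreducible representation in $SU(2)$.
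\end{corollary}
\begin{proof}
Let $W$ be $Z$ followed by its reverse. The group $\pi_1(Z)$ is perfect. So if it had no irreducible representation, all its representations in $SU(2)$ would be trivial. Every representation of $\pi_1(X_W)$ would then factor through $\Z$, and $\lfo(X_W)$ would vanish. This contradicts Corollary \ref{FOconj}.
\end{proof}

The theorem also compares the maps induced by $W$ in the two Floer theories. Let $I(Y)$ be instanton homology, with its parity chosen so that $\chi(I(Y))=2\lambda(Y)$. Let $HM^{red}(Y)$ be reduced monopole homology and $h(Y)$ the monopole Fr\o yshov invariant, with the conventions of \cite{LRS1}. We take complex coefficients, and a subscript $\zeta$ denotes the generalised $\zeta$-eigenspace of the map $W_*$.

\begin{corollary}\label{spectra}
For every homology cobordism $W$ from an integral homology sphere $Y$ to itself,
\[
\Lef(W_*\,|\,I(Y))=2\Lef(W_*\,|\,HM^{red}(Y))+2h(Y).
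\]
Moreover $\chi(I(Y)_\zeta)=2\chi(HM^{red}(Y)_\zeta)$ for every complex number $\zeta\neq1$.
\end{corollary}
\begin{proof}
By \cite[Theorem A]{LRS1}, $\lsw(X_W)+h(Y)=-\Lef(W_*\,|\,HM^{red}(Y))$. Together with (\ref{lef}) and Theorem \ref{main}, this gives the first formula. Apply it to the composites $W^n$ for $n\geq0$, where $W^0$ is the product. The second statement follows because the sequences $(\zeta^n)_{n\geq0}$ are linearly independent.
\end{proof}

\section{Perspectives}
We mention two questions which this article does not settle.

\subsection{Other cross-sections}
The conjecture (\ref{conj}) concerns all $\Z[\Z]$-homology $S^1\times S^3$. The cobordism of Section 2 makes little use of the topology of $Y$. Section 3, however, needs $\theta$ to be the only reducible flat connection on $Y$, and it needs $S^1\times Y$ as a manifold to compare with. For rational homology spheres one would require an analogue of Proposition \ref{froyshov} in the presence of abelian flat connections. For $b_1(Y)>0$ one would have to compute the contribution of $N_\theta$ rather than cancel it.

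\subsection{The two Fr\o yshov invariants}
At the eigenvalue one, Corollary \ref{spectra} compares only the sums of a Fr\o yshov invariant and an Euler characteristic. It does not show that the instanton and monopole Fr\o yshov invariants agree. A version of Proposition \ref{cobordism} for manifolds with cylindrical ends might separate the two terms.

\end{document}
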